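\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\la}{\mathrm{la}}
\DeclareMathOperator{\Hom}{Hom}
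\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Finite multiplicities for locally analytic representations]{Finite multiplicities for locally analytic and Banach representations of $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a connected reductive group $G$ over a $p$-adic field and a wavefront spherical subgroup $H$, for instance a symmetric subgroup. We prove that every admissible locally analytic representation of $G$ of finite length carries only a finite-dimensional space of continuous $H$-invariant linear forms. For admissible Banach representations with an infinitesimal character we obtain the same conclusion for every spherical subgroup. There is no restriction on $p$ or on $G$. The proofs combine results of Ardakov--Wadsley on modules of minimal dimension with a comparison of different radii of analyticity along $H$.
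\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and main result}

The study of periods and branching laws for a pair of groups $H\subset G$ begins with a finiteness question: is $\Hom_H(V,\mathbf 1)$ finite-dimensional for every irreducible representation $V$ of $G$? For real reductive groups, Kobayashi--Oshima \cite{KO} showed that the answer is positive when $H$ is spherical. Another proof, based on holonomic $D$-modules, is given in \cite{AGM}. For smooth representations of $p$-adic groups, finiteness is due to Delorme \cite{Del} for symmetric subgroups, and to Sakellaridis--Venkatesh \cite[Thm.~5.1.5]{SV} for wavefront spherical subgroups of split groups.

The representations which occur in the $p$-adic Langlands program are the admissible locally analytic and Banach representations of Schneider--Teitelbaum \cite{ST}. Much less is known about them. The irreducible ones have not been classified, even for $\mathrm{GL}_2$, and already Schur's lemma is a substantial theorem of Dospinescu--Schraen \cite{DS}, which rests on the work of Ardakov--Wadsley \cite{AW}. Invariant forms have been computed for explicit families, such as the representations coming from category $\cO$ (see \cite{Orl}). To our knowledge, the finiteness question for general irreducible representations has remained open, even for symmetric pairs. We answer it here for all wavefront subgroups.

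Let $F$ and $E$ be finite extensions of $\qp$, let $\bG$ be a connected reductive group over $F$, and let $\bH$ be a closed $F$-subgroup. Put $G=\bG(F)$ and $H=\bH(F)$. We call $H$ \emph{spherical} if $\bH$ has finitely many orbits on the flag variety of $\bG$ over $\overline F$. The \emph{wavefront} condition is recalled in Definition \ref{def:wavefront}. A locally analytic representation is \emph{$Z$-finite} if it is killed by an ideal of finite codimension in the center of the enveloping algebra. All representations have coefficients in $E$, and $\Hom_H$ means continuous equivariant maps.

\begin{thm}\label{thm:la}
Suppose that $H$ is a wavefront spherical subgroup. Let $V$ be an admissible locally $\qp$-analytic representation of $G$ which satisfies one of the following:
\begin{itemize}
\item $V$ has topologically finite length;
\item more generally, $V$ is topologically finitely generated and $Z$-finite.
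\end{itemize}
Then $\dim_E\Hom_H(V,\tau)<\infty$ for every finite-dimensional locally $\qp$-analytic representation $\tau$ of $H$.
\end{thm}

Admissible locally $F$-analytic, locally algebraic and smooth representations are all special cases. We single out two instances of the theorem. The second is a counterpart of the finiteness contained in Prasad's work on trilinear forms \cite{Pra}.

\begin{cor}\label{cor:intro}\hfill
\begin{enumerate}
\item The conclusion of Theorem \ref{thm:la} holds whenever $\bH$ is open in the group of fixed points of an $F$-involution of $\bG$.
\item If $V_1,V_2,V_3$ are admissible locally $\qp$-analytic representations of $\mathrm{PGL}_2(F)$ of finite length, then the continuous invariant trilinear forms on $V_1\times V_2\times V_3$ form a finite-dimensional space.
\end{enumerate}
\end{cor}

For Banach representations we do not need the wavefront condition, and invariance under an open subgroup of $H$ is enough.

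\begin{thm}\label{thm:banach}
Suppose that $H$ is spherical. Let $K\subset G$ be a compact open subgroup, and let $\Pi$ be an admissible Banach representation of $K$ which satisfies one of the following:
\begin{enumerate}
\item the space $\Pi^{\la}$ of locally $\qp$-analytic vectors is $Z$-finite;
\item $\Pi$ has topologically finite length as a representation of $K$.
\end{enumerate}
Then $\dim_E\Hom_{H\cap K}(\Pi,\tau)<\infty$ for every finite-dimensional continuous representation $\tau$ of $H\cap K$.
\end{thm}

The first case covers all admissible Banach representations of $G$ with an infinitesimal character, among them the Hecke eigenspaces in completed cohomology treated in \cite{DPS}.

Two natural questions are left open. We do not know whether Theorem \ref{thm:la} holds for spherical subgroups which are not wavefront. Also, our arguments give no bound independent of the representation, and in particular no multiplicity one statement.

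\subsection{Strategy}

The proof for smooth representations has two steps:
\begin{enumerate}
\item the vectors fixed by a compact open subgroup form a finite-dimensional space;
\item by averaging over compact subgroups of $H$, an invariant form is determined by its restriction to one such space (see \cite{Del,KT,SV}).
\end{enumerate}
Neither step applies as it stands to a locally analytic representation. The vectors with a given radius of analyticity usually form an infinite-dimensional Banach space, and there is no $p$-adic Haar measure with which to average.

We work instead with the dual $M$ of $V$. A small Lie lattice $\cL$ determines a finitely generated module $M(\cL)$ over the completed enveloping algebra of $\cL$. Our substitute for the first step says that the $H$-invariant forms have finite-dimensional image in $M(\cL)$. After localization on the flag variety, an invariant form generates a module whose characteristic variety is controlled by the conormal bundles of finitely many orbits. Such a module has minimal dimension, so Bernstein's inequality and Quillen's lemma from \cite{AW} apply to it. No assumption on the dimension of $M$ itself is required.

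Our substitute for the second step concerns lattices $\cL'\subset\cL$ which agree modulo the Lie algebra of $H$. We show that an invariant form which vanishes in $M(\cL)$ already vanishes in $M(\cL')$. When the index is $p$, the group and the Lie algebra each acquire one new generator. The two resulting operators differ by an automorphism of order dividing $p$, and invariant forms lie in its fixed part. A flatness argument then takes the place of averaging.

\subsection{Structure of the paper}

Section \ref{sec:notation} fixes notation, and Section \ref{sec:groups} treats wavefront subgroups and Lie lattices. The two steps above are carried out in Sections \ref{sec:radius} and \ref{sec:transfer}. We combine them in Section \ref{sec:proofs}. Appendix \ref{app} proves the part of Beilinson--Bernstein localization that we need, in a form valid for every prime.

\section{Notation}\label{sec:notation}

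\subsection{Fields}
We write $\cO$ for the ring of integers of $E$, $\varpi$ for a uniformizer and $k$ for the residue field. Our hypotheses are preserved by a finite extension of $E$ and our conclusions descend, so we enlarge $E$ when convenient. A hat denotes $p$-adic completion.

\subsection{Groups}
We view $G$ and $H$ as $p$-adic Lie groups over $\qp$, with $\qp$-Lie algebras $\fg$ and $\fh$. Fix a closed embedding $\Res_{F/\qp}\bG\subset\mathrm{GL}_N$. We put $\fg_E=\fg\otimes_{\qp}E$ and let $Z$ be the center of $U(\fg_E)$. It is a finitely generated $E$-algebra, and $\Ad(G)$ fixes it pointwise because $\bG$ is connected.

\subsection{Representations}\label{sub:reps}
From now on, ``locally analytic'' means locally $\qp$-analytic. We use the following facts from \cite{ST}. If $K$ is a uniform pro-$p$ group, its algebra $D(K)$ of $E$-valued distributions is the inverse limit of Noetherian Banach algebras $D_r(K)$, where $r\to1$ in $p^{\mathbb Q}$. If $V$ is admissible, its strong dual $M$ is coadmissible. Thus $M_r:=D_r(K)\otimes_{D(K)}M$ is finitely generated over $D_r(K)$, and $M=\varprojlim M_r$ topologically. The group acts on $M$ by $(gm)(v)=m(g^{-1}v)$.

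If $\tau$ is finite-dimensional with dual $T$, then transposition gives
$$\Hom_H(V,\tau)=\Hom_H(T,M)\subset\Hom_{\fh}(T,M).$$

\subsection{Dimension}\label{sub:dim}
The grade of a finitely generated module $S$ over a Noetherian ring $R$ is $j(S)=\inf\{i:\Ext^i_R(S,R)\ne0\}$. If $R$ is Auslander regular, the grade has the following properties (see \cite[\S2.5]{AW}):
\begin{itemize}
\item $j(S)=\min\{j(S'),j(S/S')\}$ for every submodule $S'$;
\item in a descending chain of submodules of $S\neq 0$, only finitely many successive quotients have grade $j(S)$.
\end{itemize}

\section{Group theory}\label{sec:groups}

\subsection{Wavefront subgroups}

We take the polar decomposition as our definition. For its relation to the valuation cone of $\bH\backslash\bG$, see \cite[\S5.3]{SV} and \cite{KK}.

Given a parabolic $F$-subgroup $\bP$ with Lie algebra $\fp$ and an $F$-split torus $\bA\subset\bP$, set
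$$A^+:=\{a\in\bA(F):|\alpha(a)|\ge1\text{ for every weight $\alpha$ of $\bA$ on }\fp\}.$$

\begin{defn}\label{def:wavefront}
A spherical subgroup $H$ is \emph{wavefront} if there are a compact subset $\Omega\subset G$ and finitely many pairs $(\bP_i,\bA_i)$ as above such that
$$\fg=\fh+\fp_i\ \text{ for all } i,\qquad G=\bigcup_i HA_i^+\Omega.$$
\end{defn}

\begin{lemma}\label{lem:examples}
The following subgroups are wavefront spherical:
\begin{enumerate}
\item an open subgroup $\bH$ of the fixed points of an $F$-involution $\sigma$ of $\bG$;
\item the diagonal in $\mathrm{PGL}_2^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The finiteness of the number of orbits on the flag variety is classical \cite{Spr}. By the theorem of Benoist--Oh \cite[Thm.~1.1]{BO} (see also \cite{DSe}), there are a compact set $\Omega$ and finitely many $F$-split tori $\bA$, on each of which $\sigma$ acts by inversion, such that $G$ is the union of the sets $H\bA(F)\Omega$. Fix such a torus. Each chamber for the weights of $\bA$ on $\fg$ defines a parabolic subalgebra $\fp=\fg_0\oplus\bigoplus_{\alpha>0}\fg_\alpha$, and the corresponding finitely many sets $A^+$ cover $\bA(F)$. If $X\in\fg_{-\alpha}$ with $\alpha>0$, then $\sigma X\in\fg_\alpha$, so $X=(X+\sigma X)-\sigma X\in\fh+\fp$.

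(2) The group $\mathrm{PGL}_2$ has five orbits on $(\mathbb P^1)^3$. Let $\xi_1,\xi_2,\xi_3$ be three distinct ends of the Bruhat--Tits tree, and let $o$ be their median. Let $\mathbf B_i$ be the stabilizer of $\xi_i$, and $\mathbf T_i$ the torus fixing $\xi_i$ and $\xi_{i+1}$, with indices modulo $3$. Take $\bP=\prod\mathbf B_i$ and $\bA=\prod\mathbf T_i$. The orbit of $(\xi_1,\xi_2,\xi_3)$ is open, so $\fg=\fh+\fp$.

Any three vertices lie on three rays which start at a common vertex and are otherwise disjoint. Since $\mathrm{PGL}_2(F)$ is transitive on triples of distinct ends, we may move these rays to $[o,\xi_1),[o,\xi_2),[o,\xi_3)$. Each vertex of $[o,\xi_i)$ is of the form $a_io$, where $a_i\in\mathbf T_i(F)$ acts on the nilradical of $\operatorname{Lie}\mathbf B_i$ by a scalar of absolute value at least $1$. Hence $G=HA^+\Omega$, where $\Omega$ is the stabilizer of $(o,o,o)$.
\end{proof}

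\subsection{Lattices}

\subsubsection{}
A $\zp$-lattice $\cL\subset\fg$ is \emph{small} if it is closed under the bracket and is contained in a $\mathrm{GL}_N(\qp)$-conjugate of $\mathrm M_N(\zp)$. Finite intersections and $\Ad(G)$-translates of small lattices are small. If $\cL$ is small, then
$$K(\cL):=\exp(p^3\cL)$$
is a uniform open subgroup of $G$, and $\exp(p^3(\fh\cap\cL))\subset H$. For small lattices $\cL'\subset\cL$ we have $[K(\cL):K(\cL')]=[\cL:\cL']$. The exponent $3$ lets us treat $p=2$ together with the other primes.

\subsubsection{}
Let $T$ be a finite-dimensional locally analytic representation of $H$. A small lattice $\cL$ is \emph{adapted to $T$} if
\begin{itemize}
\item $\fh\cap\cL$ stabilizes an $\cO$-lattice $T^\circ\subset T$; and
\item for $X\in p^3(\fh\cap\cL)$, the element $\exp(X)\in H$ acts on $T$ by $\sum_nX^n/n!$.
\end{itemize}
This property passes to small sublattices, and it holds for all small lattices contained in a suitable neighborhood of $0$.

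\begin{lemma}\label{lem:lattice}
Let $(\bP,\bA)$ be a pair as above with $\fg=\fh+\fp$. Every neighborhood of $0$ in $\fg$ contains a small lattice $\cL$, adapted to $T$, such that $[\cL,\cL]\subset p\cL$ and
$$\cL=(\cL\cap\Ad(a)\cL)+(\fh\cap\cL)\qquad\text{for all }a\in A^+.$$
\end{lemma}

\begin{proof}
Let $\mathcal P\subset\fp$ be a direct sum of $\cO_F$-lattices in the weight spaces of $\bA$. Then $\mathcal P\subset\Ad(a)\mathcal P$ for $a\in A^+$. Let $\mathcal H$ be a lattice in a complement of $\fh\cap\fp$ in $\fh$. The lattice $\cL=p^c(\mathcal P\oplus\mathcal H)$ has the required properties when $c$ is large.
\end{proof}

\section{Finiteness at a fixed radius}\label{sec:radius}

\subsection{The modules $M(\cL)$}

For a small lattice $\cL$, consider the Noetherian Banach algebra
$$\cU(\cL):=\widehat{U(\cL\otimes_{\zp}\cO)}[1/p].$$
By the Campbell--Hausdorff formula, $\exp(X)\mapsto\sum X^n/n!$ is an analytic group homomorphism $K(\cL)\to\cU(\cL)^\times$. It integrates to a continuous algebra homomorphism $D(K(\cL))\to\cU(\cL)$ which is the identity on $U(\fg_E)$. By continuity, this factors through some $D_r(K(\cL))$.

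Let $M$ be the dual of an admissible locally analytic representation of an open subgroup $G_0\subset G$. Whenever $K(\cL)\subset G_0$, we define
$$M(\cL):=\cU(\cL)\otimes_{D(K(\cL))}M,\qquad N(\cL):=\ker\big(M\to M(\cL)\big).$$
The $\cU(\cL)$-module $M(\cL)$ is finitely generated, so it has a canonical Banach topology.

\begin{lemma}\label{lem:basic}\hfill
\begin{enumerate}
\item If $\cL'\subset\cL$, then $N(\cL')\subset N(\cL)$. If $g\in G_0$, then $gN(\cL)=N(\Ad(g)\cL)$.
\item Fix a uniform open subgroup $K\subset G_0$ and a radius $r$. For every small lattice $\cL$ in a suitable neighborhood of $0$, the map $M\to M_r$ kills $N(\cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from the functoriality of the construction. For the second, recall that $g\mapsto\delta_g$ is a locally analytic map $K\to D_r(K)$. So if $\cL$ is close enough to $0$, its elements have norm at most $1$ in $D_r(K)$, and $\delta_{\exp X}=\sum X^n/n!$ for $X\in p^3\cL$. We obtain a continuous homomorphism $\cU(\cL)\to D_r(K)$. It is compatible with the maps from $D(K(\cL))$, because the Dirac distributions span a dense subspace. Hence $M\to M_r$ factors through $M(\cL)$.
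\end{proof}

\subsection{Tate--Weyl algebras}\label{sub:TW}

For integers $d\ge0$ and $n\ge1$, let $D_n=\cO[x_1,\dots,x_d,\varpi^n\partial_1,\dots,\varpi^n\partial_d]$. This is a Noetherian subring of the Weyl algebra $D=D_n[1/p]$. Put $\cA_n=\widehat{D_n}[1/p]$; it is flat over $D$ on both sides. We need two results of Ardakov--Wadsley.

\begin{thm}[Ardakov--Wadsley]\label{thm:AW}\hfill
\begin{enumerate}
\item The ring $\cA_n$ is Auslander regular, and every nonzero finitely generated $\cA_n$-module has grade at most $d$.
\item Let $R$ be a $\varpi$-adically complete flat $\cO$-algebra such that $R/\varpi$ is a commutative polynomial ring over $k$ in finitely many variables. Then every endomorphism of a simple $R[1/p]$-module is algebraic over $E$.
\end{enumerate}
\end{thm}

The first statement is Bernstein's inequality \cite[Thm.~B]{AW}, combined with the formula $j+\dim\mathrm{Ch}=2d$ of \cite[\S3.3]{AW}. The second is a case of Quillen's lemma for almost commutative affinoid algebras with commutative Gorenstein slice \cite[\S8]{AW}.

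\begin{lemma}\label{lem:hom}
Let $S$ and $Q$ be finitely generated $\cA_n$-modules with $j(S)\ge d$. Then $\Hom_{\cA_n}(S,Q)$ is finite-dimensional over $E$.
\end{lemma}

\begin{proof}
Every nonzero subquotient of $S$ has grade exactly $d$, so $S$ has finite length by Subsection \ref{sub:dim}. The sum of the images of all maps $S\to Q$ is finitely generated. It is therefore a quotient of some $S^{\oplus m}$, and has finite length as well. It remains to show that $\Delta=\End_{\cA_n}(S_0)$ is finite-dimensional when $S_0$ is simple. We use the standard Baire category argument (compare \cite{DS}).

The division algebra $\Delta$ is a Banach algebra, and it is algebraic over $E$ by Theorem \ref{thm:AW}(2). For each $m$, the set of $\phi\in\Delta$ such that $1,\phi,\dots,\phi^m$ are linearly dependent is closed. One of these sets has an interior point $\phi_0$. Along a line $\phi=\phi_0+t\psi$, the element $1\wedge\phi\wedge\dots\wedge\phi^m$ is a polynomial in $t$ which vanishes near $0$, hence everywhere. So all elements of $\Delta$ have degree at most $m$. By the primitive element theorem, a maximal subfield of $\Delta$ has degree at most $m$ over $E$. This gives $\dim_E\Delta\le m^2$.
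\end{proof}

\subsection{The finiteness statement}

\begin{propn}\label{prop:radius}
Suppose that $H$ is spherical. Let $M$ and $\cL$ be as above, let $I\subset Z$ be an ideal of finite codimension, and let $T$ be a finite-dimensional representation of $\fh$ over $E$. Then the map
$$\Hom_{\fh}(T,M)\longrightarrow\Hom_{\fh}\big(T,M(\cL)/IM(\cL)\big)$$
has finite-dimensional image.
\end{propn}

\begin{proof}
Enlarge $E$ so that $(\Res_{F/\qp}\bG)_E$ is split, and so that each maximal ideal of $Z$ containing $I$ comes from a weight defined over $E$. Let $\fg_\cO$ be the Lie algebra of a split reductive model over $\cO$, let $Y$ be its flag scheme, and let $d=\dim Y_E$. Put $\cU_n=\widehat{U(\varpi^n\fg_\cO)}[1/p]$.

Choose $n$ so large that $\varpi^n\fg_\cO\subset\cL\otimes\cO$ and that Lemma \ref{lem:loc} applies to each of the finitely many characters of $Z/I$. Then choose $\cL'=p^c\cL$ contained in $\varpi^n\fg_\cO$. We have homomorphisms $\cU(\cL')\to\cU_n\to\cU(\cL)$. So the map $M\to M(\cL)/IM(\cL)$ factors $\fg$-equivariantly through the finitely generated $\cU_n$-module
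$$Q=\cU_n\otimes_{\cU(\cL')}\big(M(\cL')/IM(\cL')\big).$$
It suffices to prove that $\Hom_\fh(T,Q)$ is finite-dimensional for every finitely generated $\cU_n$-module $Q$ killed by $I$. By left exactness, we may assume that $Z$ acts on $Q$ by a character.

Let $Y_w\cong\mathbb A^d_\cO$ be the Weyl group translates of the big cell. Each of them gives an action of $\fg$ by twisted vector fields, and hence a homomorphism $\cU_n\to\cA_n$. Write $Q_w=\cA_n\otimes_{\cU_n}Q$ for the corresponding base change. Lemma \ref{lem:loc} gives an injection
$$\Hom_\fh(T,Q)\hookrightarrow\bigoplus_w\Hom_\fh(T,Q_w)=\bigoplus_w\Hom_{\cA_n}(\cA_n\otimes_DS_w,\,Q_w),\qquad S_w:=D\otimes_{U(\fh_E)}T.$$

Filter $S_w$ by the order of differential operators, with $T$ in degree $0$. Since $\fh T\subset T$, the symbols of the vector fields coming from $\fh$ kill the associated graded module. So the characteristic variety of $S_w$ lies in the union of the conormal bundles to the orbits of $(\Res_{F/\qp}\bH)_E$. Over $\overline E$, both this group and $Y$ are products indexed by the embeddings of $F$, so there are finitely many orbits. The characteristic variety thus has dimension at most $d$, which means that $\Ext^i_D(S_w,D)=0$ for $i<d$. By flatness,
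$$\Ext^i_{\cA_n}(\cA_n\otimes_DS_w,\cA_n)=\Ext^i_D(S_w,D)\otimes_D\cA_n=0\qquad(i<d).$$
We conclude by Lemma \ref{lem:hom}.
\end{proof}

\section{Change of radius}\label{sec:transfer}

In this section $H$ need not be spherical. Let $M$ be the dual of an admissible locally analytic representation of $G$, and let $T$ be a finite-dimensional locally analytic representation of $H$. We fix $f\in\Hom_H(T,M)$.

\subsection{Lattices of index $p$}\label{sub:indexp}

Suppose that $\cL'\subset\cL$ are small lattices such that
\begin{equation}\label{eq:step}
[\cL:\cL']=p,\qquad[\cL,\cL]\subset\cL',\qquad\cL=\cL'+\zp X\ \text{ for some }X\in\fh.
\end{equation}
We abbreviate $\cU=\cU(\cL)$, $K=K(\cL)$ and $R=U(\cL\otimes\cO)$, and we use primes for the objects attached to $\cL'$.

\begin{lemma}\label{lem:flat}
The ring $\cU$ is flat over $\cU'$ on both sides.
\end{lemma}

\begin{proof}
We apply Emerton's version \cite[Prop.~5.3.10]{Eme} of an argument of Berthelot. It states the following. Let $R'\subset R\subset R'[1/p]$ be Noetherian, $p$-torsion-free and $p$-adically separated $\zp$-algebras. Suppose that $R$ has an exhaustive increasing ring filtration with $F_0R=R'$, whose graded ring is generated over $R'$ by finitely many central elements. Then $\widehat{R'}[1/p]\to\widehat R[1/p]$ is flat.

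In our case $[X,R']\subset R'$. Thus $F_iR=\sum_{j\le i}R'X^j$ is such a filtration, with the class of $X$ as central generator. The same applies to the opposite rings.
\end{proof}

\begin{lemma}\label{lem:step}
Assume \eqref{eq:step}, and assume that $\cL$ is adapted to $T$. If $f(T)\subset N(\cL)$, then $f(T)\subset N(\cL')$.
\end{lemma}

\begin{proof}
Put $Q=M(\cL')$, and define $\iota:T\to Q$ by $\iota(t)=1\otimes f(t)$. This map is $\fh$-equivariant, and we must show that it is zero.

\emph{Step 1: the group element.} Let $h=\exp(p^3X)\in H\cap K$. The subgroup $K'$ is normal of index $p$ in $K$, and $h\notin K'$. Hence
$$D(K)=\bigoplus_{i=0}^{p-1}h^iD(K').$$
Since $p^3X\in p^2\cL'$, the series $e=\sum_n(p^3X)^n/n!$ converges to a unit of $\cU'$. It has the following properties:
\begin{itemize}
\item $e$ and $h$ have the same image in $\cU$;
\item $e^p$ is the image of $h^p\in K'$ in $\cU'$;
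\item conjugation by $e$ on $\cU'$ is the automorphism induced by $\Ad(h)=\exp(p^3\ad X)$.
\end{itemize}
The last property shows that
$$z(u\otimes m)=ue^{-1}\otimes hm$$
is a well-defined $\cU'$-linear endomorphism of $Q=\cU'\otimes_{D(K')}M$. The second shows that $z^p=1$. So $\epsilon=\frac1p\sum_{i=0}^{p-1}z^i$ is a $\cU'$-linear projection of $Q$ onto $Q_1:=\ker(z-1)$.

Define $\phi:M\to Q_1$ by $\phi(m)=\epsilon(1\otimes m)$. This map is $D(K')$-linear, and
$$\phi(hm)=\epsilon z(e\otimes m)=e\,\phi(m).$$
It follows that the composite $M\xrightarrow{\phi}Q_1\to\cU\otimes_{\cU'}Q_1$ is $D(K)$-linear. It therefore factors through $M(\cL)$ and kills $N(\cL)$.

Since $\cL$ is adapted to $T$, we have $e\,\iota(t)=\iota(ht)=1\otimes hf(t)$ for $t\in T$. This says that $z\iota(t)=\iota(t)$. So $\iota(T)\subset Q_1$ and $\iota=\phi\circ f$. Our hypothesis now implies that
\begin{equation}\label{eq:dies}
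\iota(T)\text{ maps to zero in }\cU\otimes_{\cU'}Q_1.
\end{equation}

\emph{Step 2: the Lie algebra element.} Let $T^\circ\subset T$ be a lattice stable under $\fh\cap\cL$. Set
$$Q_2^\circ=\widehat{R'}\cdot\iota(T^\circ),\qquad Q_2=Q_2^\circ[1/p]\subset Q_1.$$
The module $Q_2^\circ$ is finitely generated over the $p$-adically complete Noetherian ring $\widehat{R'}$, so it is $p$-adically complete. The derivation $\ad X$ of $\cU'$ preserves $R'$, and hence $\widehat{R'}$. For $u\in\widehat{R'}$ and $t\in T^\circ$ we thus get
$$X\cdot u\,\iota(t)=[X,u]\,\iota(t)+u\,\iota(Xt)\in Q_2^\circ.$$
So $Q_2^\circ$ is stable under $R$, and by completeness it is an $\widehat R$-module. In other words, the action of $\cU'$ on $Q_2$ extends to $\cU$. The action map $\cU\otimes_{\cU'}Q_2\to Q_2$ is then a left inverse of the first arrow in
$$Q_2\longrightarrow\cU\otimes_{\cU'}Q_2\longrightarrow\cU\otimes_{\cU'}Q_1.$$
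The second arrow is injective by Lemma \ref{lem:flat}. The composite is therefore injective, and \eqref{eq:dies} gives $\iota=0$.
\end{proof}

\subsection{The general case}

\begin{propn}\label{prop:transfer}
Let $\cL'\subset\cL$ be small lattices with $[\cL,\cL]\subset p\cL$ and $\cL=\cL'+(\fh\cap\cL)$. Assume that $\cL$ is adapted to $T$. If $f(T)\subset N(\cL)$, then $f(T)\subset N(\cL')$.
\end{propn}

\begin{proof}
Put $\cL^{(j)}=\cL'+p^j\cL$. Then $\cL^{(0)}=\cL$, we have $\cL^{(j)}=\cL'$ for large $j$, and $[\cL^{(j)},\cL^{(j)}]\subset\cL^{(j+1)}$. Refine this chain to a chain of lattices in which each has index $p$ in the preceding one.

Two consecutive terms $\mathcal M'\subset\mathcal M$ lie between $\cL^{(j+1)}$ and $\cL^{(j)}$ for some $j$. So $[\mathcal M,\mathcal M]\subset\mathcal M'$, and both lattices are small and adapted to $T$. Since $\cL'\subset\mathcal M\subset\cL$, we also have $\mathcal M=\cL'+(\fh\cap\mathcal M)$. Thus each step satisfies \eqref{eq:step}, and we apply Lemma \ref{lem:step} repeatedly.
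\end{proof}

\section{Finite multiplicities}\label{sec:proofs}

\subsection{Locally analytic representations}

\begin{proof}[Proof of Theorem \ref{thm:la}]
By \cite[Thm.~1.1]{DS}, every continuous equivariant endomorphism of a topologically irreducible admissible locally analytic representation is algebraic over $E$. Applying this to a finite set of generators of $Z$, we see that representations of finite length are $Z$-finite. They are also topologically finitely generated. So we may assume that $V$ satisfies the second condition of the theorem.

Let $M$ and $T$ be the duals of $V$ and $\tau$, and let $v_1,\dots,v_s$ generate $V$ topologically. Each $v_j$ is a continuous linear form on $M$, so it factors through some $M_r$. By Lemma \ref{lem:basic}(2), there is a small lattice $\cL_V$ such that all $v_j$ vanish on $N(\cL_V)$. An element of $N(\Ad(g)\cL_V)=gN(\cL_V)$ then kills all the vectors $gv_j$. Hence
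\begin{equation}\label{eq:sep}
\bigcap_{g\in G}N(\Ad(g)\cL_V)=0.
\end{equation}

Let $\Omega$ and $(\bP_i,\bA_i)$ be as in Definition \ref{def:wavefront}. As $\Omega$ is compact, there are only finitely many lattices $\Ad(\omega)\cL_V$ with $\omega\in\Omega$. For each $i$, Lemma \ref{lem:lattice} applied to $(\bP_i,\bA_i)$ gives a lattice $\cL_i$ contained in all of them. We claim that the map
\begin{equation}\label{eq:inj}
\Hom_H(T,M)\longrightarrow\bigoplus_i\Hom_\fh\big(T,M(\cL_i)\big)
\end{equation}
is injective.

Let $f$ lie in the kernel, and let $g\in G$. Write $g=ha\omega$ with $h\in H$, $a\in A_i^+$ and $\omega\in\Omega$. Proposition \ref{prop:transfer} applies to the inclusion $\cL_i\cap\Ad(a)\cL_i\subset\cL_i$. Together with Lemma \ref{lem:basic}(1), it gives
$$f(T)\subset N(\cL_i\cap\Ad(a)\cL_i)\subset N(\Ad(a)\cL_i)\subset N(\Ad(a\omega)\cL_V).$$
The space $f(T)$ is stable under $h$, so $f(T)\subset N(\Ad(g)\cL_V)$. By \eqref{eq:sep} we get $f=0$, which proves the claim.

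Finally, an ideal $I\subset Z$ of finite codimension kills $M$, and hence each $M(\cL_i)$. The image of \eqref{eq:inj} is therefore finite-dimensional by Proposition \ref{prop:radius}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The first part follows from Lemma \ref{lem:examples}(1). For the second, consider the representation $V=V_1\widehat\otimes V_2\widehat\otimes V_3$ of $\mathrm{PGL}_2(F)^3$. It is admissible: we have $D_r(K^3)=D_r(K)^{\widehat\otimes3}$, and the dual of $V$ is the inverse limit of the compatible finitely generated modules $M_{1,r}\widehat\otimes M_{2,r}\widehat\otimes M_{3,r}$. It is topologically finitely generated and $Z$-finite because each $V_i$ is. Now apply Theorem \ref{thm:la} and Lemma \ref{lem:examples}(2).
\end{proof}

\subsection{Banach representations}

Let $\Pi$ be an admissible Banach representation of a uniform open subgroup $K\subset G$. Its dual $P$ is finitely generated over $\Lambda=\cO[\![K]\!][1/p]$, which is Auslander regular \cite{Ven}. We recall three facts from \cite[Prop.~4.7, Thms.~4.11 and 7.1]{ST}:
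\begin{itemize}
\item the dual of $\Pi^\la$ is $M=D(K)\otimes_\Lambda P$;
\item each $D_r=D_r(K)$ is flat over $\Lambda$;
\item a nonzero finitely generated left or right $\Lambda$-module stays nonzero after base change to $D_r$ when $r$ is close to $1$.
\end{itemize}

\begin{lemma}\label{lem:dense}
The map $P\to M_r=D_r\otimes_\Lambda P$ is injective for $r$ close to $1$.
\end{lemma}

\begin{proof}
Let $P_r$ be the kernel. These submodules decrease as $r\to1$, and $D_r\otimes_\Lambda P_r=0$ by flatness. Suppose that they are all nonzero. By Subsection \ref{sub:dim}, there are $j$ and $r_0$ such that $j(P_r)=j$ and $j(P_{r_0}/P_r)>j$ for all $r\ge r_0$. The nonzero module $\Ext^j_\Lambda(P_{r_0},\Lambda)$ then embeds in $\Ext^j_\Lambda(P_r,\Lambda)$. On the other hand,
$$\Ext^j_\Lambda(P_r,\Lambda)\otimes_\Lambda D_r=\Ext^j_{D_r}(D_r\otimes_\Lambda P_r,D_r)=0.$$
So $\Ext^j_\Lambda(P_{r_0},\Lambda)\otimes_\Lambda D_r=0$ for all $r\ge r_0$, which is a contradiction.
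\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
We may replace $K$ by a uniform open normal subgroup. Finite length is preserved by Clifford's theorem, applied to $P$. The representation $\tau$ is automatically locally analytic; let $T$ be its dual. Then $\Hom_{H\cap K}(\Pi,\tau)=\Hom_{H\cap K}(T,P)$, and composing with $P\to M$ produces $\fh$-equivariant maps. By Proposition \ref{prop:radius}, it is enough to find a small lattice $\cL$ and an ideal $I\subset Z$ of finite codimension such that
\begin{equation}\label{eq:banach}
P\longrightarrow M(\cL)/IM(\cL)\quad\text{is injective.}
\end{equation}
Lemmas \ref{lem:dense} and \ref{lem:basic}(2) provide a small lattice $\cL_0$ such that $P\to M(\cL_0)$ is injective. This settles case (1).

In case (2), enlarge $E$ so that the group splits. By left exactness we may then assume that $P$ is simple. With the notation of the proof of Proposition \ref{prop:radius}, choose $n\ge1$ with $\varpi^n\fg_\cO\subset\cL_0\otimes\cO$. Choose also a small lattice $\cL\subset\varpi^n\fg_\cO$ which is stable under $\Ad(K)$. Then $K(\cL)$ is normal in $K$. So $P$ is a finite direct sum of simple modules $P^{(i)}$ over $\Lambda'=\cO[\![K(\cL)]\!][1/p]$.

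Since $M=D(K(\cL))\otimes_{\Lambda'}P$, the injection $P\to M(\cL_0)$ factors through
$$\cU_n\otimes_{\cU(\cL)}M(\cL)=\bigoplus_i\cU_n\otimes_{\Lambda'}P^{(i)}.$$
Each summand is therefore nonzero, and has a simple quotient $Q^{(i)}$. The image of $P^{(i)}$ generates $Q^{(i)}$, so $P^{(i)}\to Q^{(i)}$ is nonzero and hence injective. By Theorem \ref{thm:AW}(2), some ideal $I\subset Z$ of finite codimension kills all the $Q^{(i)}$. The injection $P\to\bigoplus_iQ^{(i)}$ thus factors through $M(\cL)/IM(\cL)$. This proves \eqref{eq:banach}.
\end{proof}

\subsection{Remarks on the hypotheses}

\begin{rmk}
For real groups it suffices that a minimal parabolic subgroup have an open orbit on $G/H$ \cite{KO}. This weaker condition cannot replace sphericity over $\overline F$ in Theorem \ref{thm:la}. Let $G$ be the norm one group of the quaternion division algebra over $\qp$, and let $H=1$. Then $\bG$ is its own minimal parabolic subgroup, and the decomposition of Definition \ref{def:wavefront} holds with $\Omega=G$.

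Embed $G$ in $\mathrm{SL}_2(E)$ and take $s\in\zp\smallsetminus\mathbb Z$. Consider the function equal to $g_{11}^s$ on a small open subgroup and to zero elsewhere. The closed subrepresentation $V$ of $C^{\la}(G,E)$ which it generates is admissible. It has an infinitesimal character, and this is not the infinitesimal character of a finite-dimensional representation. So $V$ is infinite-dimensional, and so is $\Hom_H(V,\mathbf 1)$.
\end{rmk}

\begin{rmk}
In contrast with Theorem \ref{thm:banach}(1), $Z$-finiteness alone does not suffice in Theorem \ref{thm:la}. Take $G=\qp^\times$ and $H=1$, and let $V$ be the space of locally constant functions on $\qp^\times/p^{\mathbb Z}$. This representation is admissible, is killed by $\fg$, and has infinite-dimensional dual.
\end{rmk}

\appendix

\section{A localization lemma}\label{app}

The lemma below is a consequence of the localization theorem of \cite{AW} when $p$ is a very good prime. We include a proof for all $p$. The method is that of Noot-Huyghe \cite{NH} and of \cite[\S\S5,6]{AW}.

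Let $\fg_\cO$ be the Lie algebra of a split reductive group over $\cO$. Let $Y$ be its flag scheme, covered by the Weyl group translates $Y_w\cong\mathbb A^d_\cO$ of the big cell. Put $U_n=U(\varpi^n\fg_\cO)$ and $\cU_n=\widehat{U_n}[1/p]$.

Let $\chi:Z\to E$ be a character which comes from an $E$-rational weight. Choose a dominant weight $\lambda$ giving rise to $\chi$, and let $\cD^\lambda$ be the corresponding sheaf of twisted differential operators on $Y_E$. By Beilinson--Bernstein \cite{BB}, we have $\Gamma(Y_E,\cD^\lambda)=U(\fg_E)/(\ker\chi)$, and quasi-coherent $\cD^\lambda$-modules have no higher cohomology. Regularity of $\lambda$ is not needed for these statements.

Over each $Y_{w,E}$, identify $\cD^\lambda$ with the sheaf of ordinary differential operators. An element of $\fg_\cO$ acts by its vector field plus a function in $\varpi^{-c}\cO_Y(Y_w)$, for a constant $c\ge0$. For $n>c$, let $\cD_n$ be the sheaf of subrings on $Y$ generated by $\cO_Y$ and $\varpi^n\fg_\cO$. As $\fg_\cO$ generates the tangent sheaf, $\cD_n(Y_w)$ is the ring $D_n$ of Subsection \ref{sub:TW}. Completing, we obtain a homomorphism $\cU_n\to\cA_n$ for each $w$.

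\begin{lemma}\label{lem:loc}
Let $n>c$, and let $Q$ be a finitely generated $\cU_n$-module on which $Z$ acts by $\chi$. Then the natural map $Q\to\bigoplus_w\cA_n\otimes_{\cU_n}Q$ is injective.
\end{lemma}

\begin{proof}
Let $\widehat\cD=\varprojlim_m\cD_n/\varpi^m$. This is a coherent sheaf of rings, and its coherent modules are $\varpi$-adically complete and acyclic on affine open subsets (see \cite[\S3.3]{Ber} and \cite[\S5]{AW}). Their cohomology is thus computed by the \v Cech complex of the finite cover $\{Y_w\}$. Fix an ample line bundle $\cO_Y(1)$, and put $\cF_s=\cD_n\otimes_{\cO_Y}\cO_Y(-s)$.

\emph{Step 1.} For the order filtration, $\mathrm{gr}\,\cF_s$ is a coherent sheaf on $Y\times\Spec\Sym\fg_\cO$. Its cohomology is therefore finitely generated over $\Sym\fg_\cO\cong\mathrm{gr}\,U_n$. As $\mathrm{gr}\,H^i(Y,\cF_s)$ is a subquotient of $H^i(Y,\mathrm{gr}\,\cF_s)$, each $H^i(Y,\cF_s)$ is finitely generated over $U_n$. By the theorem of Beilinson--Bernstein, it follows that some power of $\varpi$ kills $H^i(Y,\cF_s)$ for $i>0$. For the same reason, some power of $\varpi$ kills $\Gamma(Y,\cD_n)/\overline U_n$, where $\overline U_n$ is the image of $U_n$.

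Suppose that the cohomology of a complex of flat $\cO$-modules is killed by $\varpi^b$. Then the cohomology of each reduction modulo $\varpi^m$ is killed by $\varpi^{2b}$. By the Milnor sequence, that of the completed complex is killed by $\varpi^{4b}$. Apply this to the \v Cech complex of $\cF_s$ augmented by $\Gamma(Y,\cF_s)$, and to that of $\cD_n$ augmented by $\overline U_n$. We obtain
$$H^i(Y,\widehat{\cF_s})[1/p]=0\quad(i>0),\qquad\Gamma(Y,\widehat\cD)[1/p]=\cU_n/(\ker\chi).$$

\emph{Step 2.} We claim that $H^i(Y,\cN)[1/p]=0$ for all $i>0$ and all coherent $\widehat\cD$-modules $\cN$. The torsion subsheaf of $\cN$ is killed by a power of $\varpi$, so we may assume that $\cN$ is torsion-free.

The sheaf of rings $\cD_n/\varpi$ is a quotient of $\cO_{Y_k}\otimes\Sym\fg_k$. So $\cN/\varpi$ is a coherent sheaf on a scheme which is projective over $\Spec\Sym\fg_k$. By Serre's theorems, for large $s$ the sheaf $(\cN/\varpi)(s)$ has no $H^1$ and is generated over $\cD_n/\varpi$ by finitely many global sections. The vanishing of $H^1$ lets us lift these sections successively to each $(\cN/\varpi^m)(s)$. In the limit we get a map $\widehat{\cF_s}^{\oplus a}\to\cN$ which is surjective modulo $\varpi$, and hence surjective. Its kernel is coherent. The claim follows from Step 1 by descending induction on $i$.

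\emph{Step 3.} By Step 2, the functor $\Gamma(Y,-)[1/p]$ is exact on coherent $\widehat\cD$-modules. Choose a finite presentation of $Q$ over $\cU_n/(\ker\chi)$, and scale its matrix so that the entries come from $\widehat{U_n}$. Let $\cQ$ be the $\widehat\cD$-module presented by the same matrix. Then
$$\Gamma(Y,\cQ)[1/p]=Q,\qquad\cQ(Y_w)[1/p]=\cA_n\otimes_{\cU_n}Q.$$
The lemma now follows because the $Y_w$ cover $Y$.
\end{proof}

\end{document}
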